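\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem*{key}{Keywords}
\theoremstyle{definition}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\G{\mathcal{G}}
\def\A{\mathcal{A}}
\def\Hh{\mathscr{H}^{N-1}}
\def\e{\varepsilon}

\title{\sc The size of the nodal set of segregated critical configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate the nodal set of a segregated configuration that obeys the weak reflection law of Tavares and Terracini. Its $(N-1)$--dimensional measure is at least linear in the doubling index, which is sharp, and at most polynomial. The tubular neighborhood of radius $r$ of the singular set has volume $O(r^{2-\e})$, again with a polynomial constant. No constant depends on the number of components. In particular, the lower bound in Yau's conjecture and a polynomial upper bound hold for critical spectral equipartitions of a flat torus, minimal or not. The proofs rest on a differential inequality for the limits of the logarithms of configurations of large frequency.
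\end{abstract}

\begin{key}
Segregation, Nodal Volume, Almgren's Frequency, Carleman Estimates, Spectral Partitions.
\end{key}

\section{Introduction}

\subsection{Statement of the results}

Let $\Omega\subset\R^N$ be a bounded domain, $N\ge2$. We consider vectors $U=(u_1,\dots,u_h)\not\equiv0$ of nonnegative Lipschitz functions with $u_iu_j\equiv0$ for $i\ne j$, such that
\begin{equation}\label{eq:pde}
-\Delta u_i=f_i(x,u_i)\ \text{ in }\{u_i>0\},\qquad |f_i(x,s)|\le d\,s\ \text{ for }0\le s\le\|U\|_\infty ,
\end{equation}
where the $f_i$ are of class $C^1$. The components are coupled only by the \emph{weak reflection law}: for each $x_0\in\Omega$ and almost every $r<\operatorname{dist}(x_0,\partial\Omega)$,
\begin{multline}\label{eq:law}
\frac{d}{dr}\Big(\frac1{r^{N-2}}\int_{B_r(x_0)}|\nabla U|^2\Big)=\frac2{r^{N-2}}\int_{\partial B_r(x_0)}|\partial_rU|^2\\
+\frac2{r^{N-1}}\int_{B_r(x_0)}\sum_if_i(x,u_i)\,\nabla u_i\cdot(x-x_0).
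\end{multline}
Tavares and Terracini \cite{TT} proved that the nodal set $\Gamma_U=\{U=0\}$ is a $C^{1,\alpha}$ hypersurface outside a closed singular set $S_U$ of dimension at most $N-2$. We ask how large these two sets are. Our main results are the following.

\begin{teo}\label{teo:upper}
Let $U$ satisfy \eqref{eq:pde} and \eqref{eq:law} in $B_2$, and suppose that $\|U\|_{L^2(B_2)}\le e^{\Lambda}\|U\|_{L^2(B_1)}$. Then
\begin{equation}\label{eq:upper}
\Hh(\Gamma_U\cap B_1)\le C(1+\Lambda+d)^{\beta},
\end{equation}
where $C$ and $\beta$ depend only on $N$. Moreover, for $\e\in(0,1)$ and $r\in(0,1]$,
\begin{equation}\label{eq:sing}
\big|\{x:\operatorname{dist}(x,S_U\cap B_1)<r\}\big|\le C_\e(1+\Lambda+d)^{\beta_\e}\,r^{2-\e},
\end{equation}
where $C_\e$ and $\beta_\e$ depend only on $N$ and $\e$.
\end{teo}

\begin{teo}\label{teo:lower}
Let $U$ satisfy \eqref{eq:pde} and \eqref{eq:law} in $B_2$ with $d\le1$, and let $U(0)=0$. Then
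\[
\Hh(\Gamma_U\cap B_1)\ge c\,\Big(1+\log\frac{\sup_{B_{1/2}}|U|}{\sup_{B_{1/4}}|U|}\Big),
\]
where $c>0$ depends only on $N$.
\end{teo}

The configurations $|\mathrm{Re}\,(x_1+ix_2)^{k/2}|$, $k\ge2$, show that the linear dependence in Theorem \ref{teo:lower} is optimal. Consequences for spectral partitions and for strongly competing systems are given in Section \ref{sec:appl}.

\begin{defin}
We denote by $\G_d(\Omega)$ the class of configurations described above, with any finite number of components. For $K\ge1$ we put $\G^K=\G_{K^{-2}}(B_{2K})$.
\end{defin}

\noindent\textbf{Notations.} We write $u=|U|=u_1+\dots+u_h$, and we drop the subscript of $\Gamma_U$ and $S_U$. Thus $|\nabla u|=|\nabla U|$ a.e., and $-\Delta u=Vu$ in $\Omega\setminus\Gamma$ with $|V|\le d$. The cube $[-1,1]^N$ is denoted by $Q$. The positive constants $c,C$ may change from line to line, and never depend on $h$.

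\begin{rem}
(a) The positive and negative parts of a harmonic function form an element of $\G_0$. In that case the linear upper bound is due to Donnelly and Fefferman \cite{DF} and Lin \cite{Lin}, and it uses analyticity. For a single equation with smooth coefficients, Logunov \cite{Log1} replaced the bound of Hardt and Simon \cite{HS} by a polynomial one. In \cite{Log2} he proved Nadirashvili's conjecture, that is, the lower bound by a constant. Logunov, Priya and Sartori \cite{LPS} obtained for harmonic functions the lower bound with the doubling index raised to the power $1-\e$.

(b) For segregated configurations the qualitative theory is due to Caffarelli and Lin \cite{CL} and to \cite{TT}. Alper \cite{Alp} proved that the singular set of an optimal partition is rectifiable, with locally finite $(N-2)$--dimensional measure; see \cite{Dees} for maps into buildings and \cite{OV} for triple junctions. These results do not make the dependence on the frequency explicit. For a single equation, estimates of the type \eqref{eq:sing} were introduced in \cite{CNV}, and \cite{NV} reaches $\e=0$ with the constant $C^{\Lambda^2}$.

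(c) The upper bounds fall short of what one may hope for. The exponent $\beta$ comes from a compactness argument. We do not prove \eqref{eq:upper} with $\beta=1$, even for $d=0$, and we do not prove \eqref{eq:sing} with $\e=0$.
\end{rem}

\subsection{Motivations and heuristic considerations}

Around a triple junction there is no choice of signs that turns $U$ into a solution of a single equation. The junctions are part of the unknown and can be densely distributed, as in a fine honeycomb. Hence $U$ has no holomorphic extension of a definite size, and the results on elliptic equations quoted above do not apply to it.

We start from the observation that the reflection law justifies the integrations by parts in a Carleman estimate. Consider configurations $U_k$ with frequencies $\Lambda_k\to\infty$, and an upper limit $\varphi$ of $\Lambda_k^{-1}\log|U_k|$. Carleman estimates imply that, in the viscosity sense,
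\begin{equation}\label{eq:visc}
\max_{\Pi\ni\nabla\varphi}\ \operatorname{tr}_\Pi D^2\varphi\ge0,
\end{equation}
where $\Pi$ runs over the two--dimensional linear subspaces containing $\nabla\varphi$, and $\operatorname{tr}_\Pi$ is the trace of the restriction to $\Pi$. This is the negation of H\"ormander's pseudoconvexity condition \cite{Hor} for the weight $-\varphi$. The function $\log|x|$ gives equality; it is a limiting weight in the sense of \cite{KSU}. Points that keep almost all the frequency at small scales become logarithmic poles of $\varphi$, and a single barrier shows that they lie in a plane of codimension two.

This rigidity statement takes the place of the simplex and hyperplane lemmas of \cite{Log1}, from which we borrow the induction on the frequency. A count near codimension two for gradients of harmonic functions is in \cite{FG}. At bounded frequency we use cone splitting, as in \cite{CNV}. For the lower bound we follow the growth of $u$ along parallel segments, an idea of \cite{Log2}, after a Remez--type estimate in the spirit of \cite{LM}. An induction on scales would then lose a constant at each step. To avoid this, we show that the nodal measure controls the sets of large frequency \emph{summed over all scales} (Proposition \ref{prop:sum}).

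Section \ref{sec:prel} collects the facts needed from \cite{TT} and treats bounded frequencies. The Carleman estimates are proved in Section \ref{sec:carl}, and \eqref{eq:visc} is studied in Section \ref{sec:blow}. Theorems \ref{teo:upper} and \ref{teo:lower} are proved in Sections \ref{sec:upper} and \ref{sec:lower}, and Section \ref{sec:appl} contains the applications.

\section{Preliminaries}\label{sec:prel}

It is convenient to add one to Almgren's frequency. We set
\[
H(x,r)=\frac1{r^{N-1}}\int_{\partial B_r(x)}u^2,\qquad
\nu(x,r)=1+\frac{r^{2-N}}{H(x,r)}\int_{B_r(x)}\big(|\nabla u|^2-Vu^2\big).
\]
The next statement gathers Theorems 1.1, 2.2 and 5.7, Corollaries 2.7 and 5.8, Lemma 6.1 and the proof of Corollary 3.12 in \cite{TT}.

\begin{teo}[\cite{TT}]\label{teo:TT}
There are $C_0,r_0,\delta_N>0$, depending only on $N$, with the following properties.
\begin{itemize}
\item[(a)] If $U\in\G_d(\Omega)$, then $S$ is relatively closed and has Hausdorff dimension at most $N-2$. Near each point of $\Omega\setminus S$ we have $u=|w|$, where $w\in W^{2,p}$ for all finite $p$, $-\Delta w=Vw$, and $\nabla w\ne0$ on $\Gamma$.
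\item[(b)] The limit $\nu(x,0^+)$ equals $1$ outside $\Gamma$, equals $2$ on $\Gamma\setminus S$, and is at least $2+\delta_N$ on $S$.
\item[(c)] If $U\in\G_1(B_2)$ and $x\in B_1$, then on $(0,r_0]$ the function $H(x,\cdot)$ is positive, $r\partial_r\log H=2(\nu-1)$, and $e^{C_0r}\nu(x,r)$ is nondecreasing.
\item[(d)] If $d=0$ and $\nu(x,\cdot)$ is constant, then $U$ is homogeneous of degree $\nu-1$ about $x$. If this degree is one, then $u(y)=a|(y-x)\cdot e|$ for some $a>0$ and some unit vector $e$.
\end{itemize}
\end{teo}

We decrease $r_0$ so that $r_0\le1$ and $e^{C_0r_0}\le2$. Since $\Delta u\ge-du$ in the sense of distributions, $u$ satisfies Caccioppoli's inequality and the local maximum estimate for subsolutions. If $U\in\G^K$, $x\in B_K$ and $\rho\le1/2$, then $U(x+\rho\,\cdot)\in\G^K$. We use this rescaling without further comment. By (b) and (c), for $U\in\G^K$ and $x\in B_K$,
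\begin{equation}\label{eq:mono}
\tfrac12\le\nu(x,r)\le e^{C_0R/K}\nu(x,R)\le2\nu(x,R),\qquad 0<r\le R\le r_0K .
\end{equation}
We shall also use the quantities
\begin{gather*}
\nu^*(x,r)=\sup_{0<s\le r}\nu(x,s),\qquad m(x,r)=\log\sup_{B_r(x)}u,\\
D(x,r)=m(x,2r)-m(x,r).
\end{gather*}

\begin{lemma}\label{lem:basic}
Let $U\in\G^K$ and $x,y\in B_K$, and let all the radii below be at most $r_0K$. There are constants $c,C,C_*,D_0$, depending only on $N$, such that
\begin{itemize}
\item[(i)] $\frac12\log H(x,r)-C\le m(x,r)\le\frac12\log H(x,\theta r)+C(N,\theta)$ for every $\theta>1$;
\item[(ii)] $c\,\nu(x,r)-C\le D(x,r)\le C\,\nu(x,4r)$;
\item[(iii)] $\nu^*(x,r)\le C_*\,\nu(y,16r)$ if $|x-y|\le r$;
\item[(iv)] if $D(x,r)>D_0$, then $\Gamma$ meets $B_{3r}(x)$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\nu\ge1/2$, the function $rH(x,r)$ is nondecreasing, so that $\int_{B_R(x)}u^2\le R^NH(x,R)$. The local maximum estimate now gives (i). By (i),
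\[
\tfrac12\log\frac{H(x,2r)}{H(x,3r/2)}-C\le D(x,r)\le\tfrac12\log\frac{H(x,4r)}{H(x,r)}+C,
\]
and (ii) follows from Theorem \ref{teo:TT}(c) and \eqref{eq:mono}. If $|x-y|\le r$, then $B_r(y)\subset B_{2r}(x)$ and $B_{4r}(x)\subset B_{8r}(y)$. Hence $D(x,2r)\le D(y,r)+D(y,2r)+D(y,4r)$, and (ii) gives (iii). Finally, (iv) is Harnack's inequality.
\end{proof}

The following compactness lemma is proved as in \cite[Section 3]{TT}. Working with the scalar function $u$ makes it independent of the number of components.

\begin{lemma}\label{lem:comp}
Let $U_k\in\G^{K_k}$ with $K_k\to\infty$, and let $u_k=|U_k|$ be locally uniformly bounded in a ball $B$. Then a subsequence converges to some $u$, locally uniformly and in $H^1_{\rm loc}(B)$. If $u\not\equiv0$, then $u$ is an element of $\G_0$, with one component, on every smaller ball. In this case $\nu_k(x_k,r)\to\nu_u(x,r)$ whenever $x_k\to x$ and $\overline{B_r(x)}\subset B$.
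\end{lemma}

\begin{proof}
At a zero $x$ of $u_k$ we have $\nu_k(x,r)\ge2-Cr$, by Theorem \ref{teo:TT}(b) and \eqref{eq:mono}. Integrating and using Lemma \ref{lem:basic}(i), we find $u_k\le C\operatorname{dist}(\cdot,\Gamma_k)$ on compact subsets of $B$. Interior gradient estimates outside $\Gamma_k$ then give a uniform local Lipschitz bound. A subsequence therefore converges locally uniformly, and the limit is harmonic where it is positive.

The measures $\Delta u_k+V_ku_k$ are nonnegative, hence locally uniformly bounded. Testing them with $\chi(u_k-u)$, where $\chi$ is a cut-off function, gives strong convergence in $H^1_{\rm loc}$. Thus the integrated form of \eqref{eq:law} passes to the limit. If $u\not\equiv0$, its zero set has empty interior, so $H_u>0$ by the maximum principle. The convergence of the frequencies follows.
\end{proof}

\begin{lemma}\label{lem:reg}
There are $\delta\in(0,\min\{1,\delta_N\})$ and $K_0\ge1/r_0$, depending only on $N$, such that the following holds. If $U\in\G^K$ with $K\ge K_0$, $U(0)=0$ and $\nu^*(0,1)\le2+\delta$, then
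\[
c\le\Hh(\Gamma\cap B_{1/4})\le C .
\]
\end{lemma}

\begin{proof}
Let $K_k\to\infty$, $U_k(0)=0$, $\nu_k^*(0,1)\to2$ and $H_k(0,1)=1$. It suffices to show that, along a subsequence, $\Hh(\Gamma_k\cap B_{1/4})$ tends to the measure of an $(N-1)$--disk of radius $1/4$.

We have $H_k(0,1/2)\ge c$, so Lemma \ref{lem:comp} gives a nontrivial limit in $B_1$ with $\nu(0,\cdot)\equiv2$. This limit is $a|x\cdot e|$. Consequently $\nu_k(x,1/4)\to2$ uniformly for $x\in\Gamma_k\cap B_{1/2}$, and $B_{1/2}$ contains no singular point of $U_k$ for large $k$. The germs $w$ of Theorem \ref{teo:TT}(a) are unique up to sign. As $B_{1/2}$ is simply connected, they can be glued to a solution $w_k$ of $-\Delta w_k=V_kw_k$ in $B_{1/2}$ with $|w_k|=u_k$. A subsequence of $w_k$ converges in $C^1_{\rm loc}$ to $\pm a\,x\cdot e$, and the implicit function theorem concludes the proof.
\end{proof}

From now on $\delta$ and $K_0$ are fixed.

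\begin{lemma}\label{lem:base}
If $U\in\G^K$ with $K\ge K_0$, $U(0)=0$ and $\nu^*(0,1)\le\Lambda$, then $\Hh(\Gamma\cap B_1)\ge c(N,\Lambda)>0$.
\end{lemma}

\begin{proof}
Since $U(\rho\,\cdot)\in\G^{K/\rho}$, it is enough to consider $K\ge K(N,\Lambda)$. Suppose then that $K_k\to\infty$, $H_k(0,1)=1$ and $\Hh(\Gamma_k\cap B_1)\to0$. Lemma \ref{lem:comp} gives a limit $u\not\equiv0$ with $u(0)=0$.

Closed $\Hh$--null sets are removable for Lipschitz harmonic functions. If $\Gamma_u\subset S_u$, then $u$ would be harmonic, against the strong maximum principle. Hence there is a point $x\in\Gamma_u\setminus S_u$. Choose a small $\rho$ with $\nu_u(x,\rho)<2+\delta$. There are zeros $x_k\to x$ of $u_k$, for otherwise $u$ would be harmonic near $x$. For large $k$ we have $\nu_k^*(x_k,\rho)\le2+\delta$, and Lemma \ref{lem:reg} gives $\Hh(\Gamma_k\cap B_1)\ge c\rho^{N-1}$, a contradiction.
\end{proof}

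\section{Carleman estimates under the weak reflection law}\label{sec:carl}

Let $U\in\G_d(\Omega)$, $\chi\in C_c^\infty(\Omega)$ and $v=\chi u$. We denote by
\begin{equation}\label{eq:lap}
\Delta'v=-Vv+2\nabla\chi\cdot\nabla u+u\Delta\chi
\end{equation}
the Laplacian of $v$ in $\Omega\setminus\Gamma$. It is a bounded function, defined almost everywhere, and it does not include the measure carried by $\Gamma$.

\begin{lemma}\label{lem:ident}
Let $\psi$ and $\gamma$ be smooth near the support of $\chi$, and let $\tau>0$. Put $z=e^{\tau\psi}v$, $g=\Delta\psi+2\gamma$ and $Z=-2\nabla\psi\cdot\nabla z-gz$. Then
\begin{multline}\label{eq:ident}
\int e^{\tau\psi}(\Delta'v)\,Z=\int\Big(\tau Z^2+2\tau\gamma zZ-\tfrac12(\Delta g)z^2\Big)\\
+2\int(D^2\psi+\gamma I)(\nabla z,\nabla z)+2\tau^2\int(D^2\psi-\gamma I)(\nabla\psi,\nabla\psi)\,z^2 .
\end{multline}
\end{lemma}

\begin{proof}
Outside $\Gamma$ we have $e^{\tau\psi}\Delta'v=\Delta z+\tau^2|\nabla\psi|^2z+\tau Z+2\tau\gamma z$. A direct computation shows that there the integrand on the left of \eqref{eq:ident}, minus the integrand on the right, is the divergence of
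\[
Y=Z\,\nabla z+|\nabla z|^2\nabla\psi+\tfrac12z^2\nabla g-\tau^2z^2|\nabla\psi|^2\nabla\psi .
\]
The field $Y$ and both integrands are quadratic in $u$ and its derivatives. They are therefore unchanged when $u$ is replaced by the local function $w$ of Theorem \ref{teo:TT}(a). It follows that $Y\in W^{1,2}_{\rm loc}(\Omega\setminus S)$. Moreover $Y$ has compact support, and $Y$ and $\operatorname{div}Y$ are bounded.

Since $\Hh(S)=0$, there are Lipschitz functions $0\le\zeta_j\le1$, vanishing near $S\cap\operatorname{supp}\chi$, with $\zeta_j\to1$ a.e.\ and $\|\nabla\zeta_j\|_{L^1}\to0$. Hence $\int\operatorname{div}Y=-\lim\int Y\cdot\nabla\zeta_j=0$.
\end{proof}

\begin{prop}\label{prop:carl}
There are $C$ and $\tau_0$, independent of $U$ and $\chi$, such that
\begin{equation}\label{eq:carl}
\tau^3\int e^{2\tau\psi}v^2\le C\int e^{2\tau\psi}(\Delta'v)^2\qquad\text{for }\tau\ge\tau_0,
\end{equation}
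in each of the following cases.
\begin{itemize}
\item[(i)] $\psi=1/|x|$ and $\operatorname{supp}\chi\subset B_1\setminus\{0\}$.
\item[(ii)] $\psi$ is smooth near a point $p$, $\nabla\psi(p)\ne0$, $\operatorname{tr}_\Pi D^2\psi(p)>0$ for every plane $\Pi\ni\nabla\psi(p)$, and $\chi$ is supported in a small ball around $p$. The ball and the constants depend only on $\psi$.
\end{itemize}
\end{prop}

\begin{proof}
The left side of \eqref{eq:ident} is at most $\frac\tau2\int Z^2+\frac1{2\tau}\int e^{2\tau\psi}(\Delta'v)^2$. It is enough to bound the right side from below by $\frac\tau2\int Z^2+c\tau^2\int z^2$. In both cases we use $2\tau\gamma zZ\ge-\frac\tau4Z^2-4\tau\gamma^2z^2$.

In case (i) take $\gamma=|x|^{-3}$. The eigenvalues of $D^2\psi$ are $2|x|^{-3}$ in the radial direction and $-|x|^{-3}$ in the others. Thus $D^2\psi+\gamma I\ge0$ and $(D^2\psi-\gamma I)(\nabla\psi,\nabla\psi)=|x|^{-7}$. Since $\gamma^2+|\Delta g|\le C|x|^{-7}$, the bound holds for large $\tau$.

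In case (ii) let $n=\nabla\psi(p)/|\nabla\psi(p)|$. By assumption there is a constant $\gamma$ with $-\psi_{\xi\xi}(p)<\gamma<\psi_{nn}(p)$ for all unit vectors $\xi\perp n$. Near $p$ we then have $(D^2\psi-\gamma I)(\nabla\psi,\nabla\psi)\ge c$ and
\[
(D^2\psi+\gamma I)(\nabla z,\nabla z)\ge-C(\nabla\psi\cdot\nabla z)^2\ge-C(Z^2+z^2).
\]
Again the bound holds for large $\tau$.
\end{proof}

\begin{coro}\label{coro:small}
Under the assumptions of Theorem \ref{teo:upper}, put $P=1+\Lambda+d$. For $x\in\overline{B_1}$ and $0<r\le1/4$,
\[
\|u\|_{L^2(B_r(x))}\ge e^{-CP/r}\,\|u\|_{L^2(B_2)} .
\]
\end{coro}

\begin{proof}
Let $\|u\|_{L^2(B_2)}=1$ and $I(x,r)=\|u\|_{L^2(B_r(x))}$. Apply Proposition \ref{prop:carl}(i) with center $x$, taking $\chi=1$ for $r/2\le|y-x|\le3/4$ and $\chi=0$ unless $r/4<|y-x|<7/8$. If $\tau\ge C(1+d)$, the term $Vv$ in \eqref{eq:lap} is absorbed. With Caccioppoli's inequality we get
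\[
e^{2\tau}\|u\|_{L^2(B_{1/2}(x)\setminus B_{r/2}(x))}\le C\tau\big(r^{-2}e^{4\tau/r}I(x,r)+e^{4\tau/3}\big),
\]
and so $I(x,1/2)\le e^{5\tau/r}I(x,r)+e^{-\tau/2}$. If $I(x,1/2)\ge e^{-t}$ with $t\ge P$, the choice $\tau=Ct$ gives $I(x,r)\ge e^{-Ct/r}$.

At some point of $\overline{B_1}$ we have $I(x,1/2)\ge e^{-CP}$. Since $I(x',1/2)\ge I(x,1/4)$ for $|x-x'|\le1/4$, eight applications of the above implication extend this bound, with a larger $C$, to every point of $\overline{B_1}$. One more application ends the proof.
\end{proof}

\section{Blowup sequences with unbounded frequency}\label{sec:blow}

Let $U_k\in\G^{K_k}$, with $K_k\to\infty$, and let $\tau_k\to\infty$. Assume that the functions $\varphi_k=\tau_k^{-1}\log|U_k|$ are locally uniformly bounded above. Their upper limit
\begin{equation}\label{eq:phi}
\varphi(x)=\sup\big\{\limsup_k\varphi_k(x_k):\ x_k\to x\big\}\in[-\infty,\infty)
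\end{equation}
is upper semicontinuous on $\R^N$. We first give \eqref{eq:visc} a precise meaning.

\begin{prop}\label{prop:visc}
Let $\Phi$ be smooth near $p$, with $\nabla\Phi(p)\ne0$. If $\varphi-\Phi$ has a finite local maximum at $p$, then $\operatorname{tr}_\Pi D^2\Phi(p)\ge0$ for some plane $\Pi\ni\nabla\Phi(p)$.
\end{prop}

\begin{proof}
Suppose not. After adding $|x-p|^4$ and a constant to $\Phi$, we may assume that the maximum is strict and equal to zero. Choose $\rho$ so small that it is a strict maximum on $\overline{B_{4\rho}(p)}$, and that Proposition \ref{prop:carl}(ii) applies in this ball to $\psi=-\Phi$. Write $u_k=|U_k|$. By \eqref{eq:phi} and compactness there is $\sigma>0$ such that, for large $k$,
\[
e^{-\tau_k\Phi}u_k\le e^{-\sigma\tau_k}\qquad\text{on }\{\rho\le|x-p|\le4\rho\}.
\]
Take $\chi\in C_c^\infty(B_{3\rho}(p))$ with $\chi=1$ on $B_{2\rho}(p)$, and apply \eqref{eq:carl} with $\tau=\tau_k$. The potential is absorbed. The gradient term in \eqref{eq:lap} is estimated by Caccioppoli's inequality, with the cut-off function multiplied by $e^{-\tau_k\Phi}$. We obtain
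\[
\|e^{-\tau_k\Phi}u_k\|_{L^2(B_{2\rho}(p))}\le C\tau_ke^{-\sigma\tau_k}.
\]
On the other hand, along a subsequence there are points $x_k\to p$ at which $e^{-\tau_k\Phi}u_k=e^{o(\tau_k)}$. By the local maximum estimate in $B_{1/\tau_k}(x_k)$, the left side is at least $c\tau_k^{-N/2}e^{o(\tau_k)}$. This is a contradiction.
\end{proof}

\begin{prop}[Poles lie in codimension two]\label{prop:rigid}
Let $y_0,\dots,y_{N-1}\in\R^N$ satisfy $\varphi(x)\le\log|x-y_j|$ for all $x$ and $j$. Assume that every sphere centered at $y_0$ contains a point $x$ with $\varphi(x)=\log|x-y_0|$. Then $y_0,\dots,y_{N-1}$ are affinely dependent.
\end{prop}

\begin{proof}
Otherwise we may assume that $y_0=0$ and that $y_1,\dots,y_{N-1}$ span $e_N^\perp$. We call $x\ne0$ a \emph{contact point} if $\varphi(x)=\log|x|$.

\smallskip
\noindent STEP 1. A concave function of the contact directions.

Let $W=\{\theta\in S^{N-1}:\theta\cdot y_j\le0\text{ for all }j\}$ and $e=\sum_jy_j$. On $W$ we have $\theta\cdot e\le0$, with equality only at $\pm e_N$. For $\mu>0$ consider $G(\theta)=-\theta\cdot e+\mu\theta_N^2$. Its second derivative at $\theta$ along the great circle with unit tangent $\xi$ is
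\[
G_{\xi\xi}=\theta\cdot e+2\mu(\xi_N^2-\theta_N^2)\le\theta\cdot e+\mu(2-4\theta_N^2).
\]
This is negative on $W\cap\{\theta_N^2\ge3/4\}$, and also on the rest of $W$ if $\mu$ is small. We fix such a $\mu$. Then there are $\kappa>0$ and a neighborhood $W'$ of $W$ on which $G_{\xi\xi}\le-3\kappa$ for every $\xi$.

A contact point satisfies $|x|\le|x-y_j|$, that is, $x\cdot y_j\le|y_j|^2/2$. Hence there is $R_1$ such that $x/|x|\in W'$ for all contact points with $|x|\ge R_1$.

\smallskip
\noindent STEP 2. The barrier.

Choose $T>0$ with $\kappa T^2>\operatorname{osc}G$, and put $R=R_1e^T$. On the annulus $Re^{-T}\le|x|\le Re^T$ define
\[
g(x)=G(x/|x|)+\kappa\log^2(|x|/R),\qquad\Phi_\eta=\log|x|+\eta g\quad(\eta>0).
\]
Let $p_\eta$ be a maximum point of $\varphi-\Phi_\eta$ on the annulus, and let $q$ be a contact point with $|q|=R$. Then
\[
0\ge\varphi(p_\eta)-\log|p_\eta|\ge\eta\big(g(p_\eta)-g(q)\big).
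\]
Along a sequence $\eta\to0$, the points $p_\eta$ therefore converge to a contact point $p$ with $g(p)\le\max G$. By the choice of $T$, this point is interior to the annulus.

The trace of $D^2g(p)$ on a plane containing the vector $p$ is the two--dimensional Laplacian of the restriction of $g$ to that plane. By Step 1 it equals
\[
|p|^{-2}(2\kappa+G_{\xi\xi})\le-\kappa|p|^{-2}.
\]
Now let $\Pi$ be any plane containing $\nabla\Phi_\eta(p_\eta)$. The angle $\vartheta$ between $p_\eta$ and $\Pi$ is $O(\eta)$, and the trace on $\Pi$ of the Hessian of $\log|x|$ at $p_\eta$ is $2|p_\eta|^{-2}\sin^2\vartheta=O(\eta^2)$. Thus, uniformly in $\Pi$,
\[
\operatorname{tr}_\Pi D^2\Phi_\eta(p_\eta)\le-\eta\kappa|p|^{-2}+o(\eta)<0 .
\]
This contradicts Proposition \ref{prop:visc}.
\end{proof}

\section{Measure estimates for nodal and singular sets}\label{sec:upper}

In what follows $L$ is an integer with $L\ge\max\{8\sqrt N,\,64/r_0,\,K_0\}$, and $K=L^2$. We define
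\[
\A(\Lambda)=\{U\in\G^K:\ \nu^*(x,L)\le\Lambda\ \text{ for every }x\in Q\}.
\]
By Lemma \ref{lem:basic}(iii),
\begin{equation}\label{eq:recenter}
U\in\A\big(C_*\,\nu(0,16L)\big)\qquad\text{for every }U\in\G^K .
\end{equation}
The point of the next lemma is that $L_0$ does not depend on $\Lambda$.

\begin{lemma}\label{lem:pinch}
For every $\eta>0$ there is $L_0=L_0(N,\eta)$ with the following property. If $L\ge L_0$, $\Lambda\ge2+\delta$ and $U\in\A(\Lambda)$, then the set
\[
\{y\in Q:\ \nu^*(y,1/L)>(1-1/L)\Lambda\}
\]
lies within distance $\eta$ of an affine plane of dimension $N-2$.
\end{lemma}

\begin{proof}
Otherwise there are $L_k\to\infty$, $\Lambda_k$ and $U_k$ for which this set contains points $y_0^k,\dots,y_{N-1}^k$, each at distance at least $\eta$ from the affine span of the preceding ones. We may assume that they converge to affinely independent points $y_j$, and that $H_k(y_0^k,1)=1$. By \eqref{eq:mono},
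\begin{equation}\label{eq:pinch}
e^{-C_0/L_k}(1-1/L_k)\le\frac{\nu_k(y_j^k,r)}{\Lambda_k}\le1\qquad\text{for }1/L_k\le r\le L_k .
\end{equation}
Up to a subsequence, one of two cases occurs.

\smallskip
\noindent CASE 1. $\Lambda_k\to\Lambda<\infty$.

By Lemma \ref{lem:comp} there is a nontrivial limit $u$ on $\R^N$ with $\nu_u(y_j,\cdot)\equiv\Lambda$. It is homogeneous of degree $\Lambda-1>1$ about each $y_j$. Subtracting the Euler identities gives $(y_j-y_0)\cdot\nabla u=0$, so $u$ depends on one variable. It is then affine where it is positive, which is incompatible with its degree.

\smallskip
\noindent CASE 2. $\Lambda_k\to\infty$.

Let $a_j^k=(2\Lambda_k)^{-1}\log H_k(y_j^k,1)$. We integrate \eqref{eq:pinch} and use Lemma \ref{lem:basic}(i) with $\theta$ arbitrarily close to one. For every fixed $r>0$ this gives
\[
\Lambda_k^{-1}m_k(y_j^k,r)=a_j^k+\log r+o(1).
\]
The inclusions $B_r(y_i^k)\subset B_{r+2\sqrt N}(y_j^k)$, with $r$ arbitrarily large, show that $a_i^k-a_j^k\to0$. As $a_0^k=0$, all the $a_j^k$ tend to zero.

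Define $\varphi$ by \eqref{eq:phi} with $\tau_k=\Lambda_k$. Then $\varphi(x)\le\log|x-y_j|$ for all $j$. At a limit $x$ of maximum points of $|U_k|$ on $\overline{B_r(y_0^k)}$ we have $\varphi(x)\ge\log r$, and therefore $|x-y_0|=r$ and $\varphi(x)=\log r$. This contradicts Proposition \ref{prop:rigid}.
\end{proof}

\begin{prop}\label{prop:count}
Given $\e\in(0,1)$, there are $L$, $C$ and $\alpha\ge2$, depending only on $N$ and $\e$, such that the following holds. If $U\in\A(\Lambda)$, $t\ge2+\delta$ and $0<r\le1$, then the set $\{x\in Q:\nu^*(x,r)>t\}$ can be covered by at most
\[
C(\Lambda/t)^\alpha\,r^{-(N-2+\e)}
\]
balls of radius $r$.
\end{prop}

\begin{proof}
Divide $Q$ into $A^N$ equal closed cubes. At most $C_1A^{N-2}$ of them come within distance $1/A$ of a given $(N-2)$--plane, where $C_1=C_1(N)$. Fix an integer $A\ge2$ with $C_1A^{-\e}\le1/2$. Then fix an admissible multiple $L$ of $A$ with $L\ge L_0(N,1/A)$. Put $\theta=1-1/L$, and choose $\alpha\ge2$ with $L^{2N}\theta^\alpha\le1/2$.

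For fixed $t$, let $n(\Lambda,r)$ be the largest covering number in the statement among all $U\in\A(\Lambda)$. It vanishes for $\Lambda\le t$. Hence the claimed bound holds for $r\ge L^{-2}$ and all $\Lambda$, if $C$ is large enough.

Let $r<L^{-2}$ and $\Lambda>t$. At most $C_1A^{N-2}$ of the above cubes meet the set of Lemma \ref{lem:pinch}, and on each of them the rescaled configuration belongs to $\A(\Lambda)$. We divide the other cubes into cubes of half-side $L^{-2}$. On these the rescaled configuration belongs to $\A(\theta\Lambda)$. Therefore
\[
n(\Lambda,r)\le C_1A^{N-2}\,n(\Lambda,Ar)+L^{2N}\,n(\theta\Lambda,L^2r).
\]
By the choice of $A$ and $\alpha$, the claimed bound passes from the radii $Ar$ and $L^2r$ to the radius $r$ with the same constant. We conclude by induction on the least integer $j$ with $A^jr\ge L^{-2}$.
\end{proof}

Let $E_r=\{x\in Q:\nu^*(x,r)>2+\delta\}$. By Theorem \ref{teo:TT}(b), these sets decrease to $S\cap Q$ as $r\downarrow0$.

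\begin{coro}\label{coro:nodal}
Let $L$ and $\alpha$ correspond to $\e=1/2$. If $U\in\A(\Lambda)$ and $\Lambda\ge1$, then
\[
\Hh(\Gamma\cap Q)\le C\Lambda^\alpha,\qquad\Hh(\Gamma\cap E_\rho)\le C\Lambda^\alpha\rho^{1/2}\quad(0<\rho\le1).
\]
\end{coro}

\begin{proof}
Let $r\le1/2$. The set $\Gamma\cap(E_{2r}\setminus E_r)$ can be covered by $C\Lambda^\alpha r^{3/2-N}$ balls of radius $r/4$ centered at its own points. By Lemma \ref{lem:reg}, the part of $\Gamma$ in each such ball has measure at most $Cr^{N-1}$. We sum over $r=2^{-j}\rho$, $j\ge1$, and recall that $\Hh(S)=0$. This proves the second estimate. In the same way $\Hh(\Gamma\cap Q\setminus E_{1/2})\le C$, and the first estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:upper}]
Fix $\e$ and the corresponding $L$ and $K=L^2$. Let $P=1+\Lambda+d$ and $\rho=(2K\sqrt P)^{-1}$, and normalize $\|u\|_{L^2(B_2)}=1$. For $x_0\in\overline{B_1}$, the configuration $\tilde U=U(x_0+\rho\,\cdot)$ belongs to $\G^K$. The local maximum estimate and Corollary \ref{coro:small} give
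\[
\sup_{B_{3/2}}u\le CP^{N/4},\qquad\sup_{B_\rho(x_0)}u\ge e^{-CP^2}.
\]
Hence $D(0,16L)\le CP^2$ for $\tilde U$. By Lemma \ref{lem:basic}(ii) and \eqref{eq:recenter}, $\tilde U\in\A(CP^2)$.

We cover $B_1$ by $CP^{N/2}$ cubes $x_0+\rho Q$. With $\e=1/2$, Corollary \ref{coro:nodal} gives \eqref{eq:upper}. Proposition \ref{prop:count} with $t=2+\delta$ gives \eqref{eq:sing} for $r\le\rho$. For $r>\rho$ the estimate \eqref{eq:sing} is immediate, because $\rho^{-2}\le CP$.
\end{proof}

\section{Proof of the sharp lower bound}\label{sec:lower}

Throughout this section $L$, $K=L^2$ and $\alpha$ are those given by Proposition \ref{prop:count} for $\e=1/2$, so they depend only on $N$. For $U\in\G^K$ we compare an inner and an outer frequency,
\[
a(x,r)=\nu(x,r/4),\qquad b(x,r)=\nu(x,16Lr),
\]
and we abbreviate $a=a(0,1)$, $b=b(0,1)$. By Lemma \ref{lem:basic}(ii) and the definition of $D$,
\begin{gather}
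a(y,16s)\ge c\,D(y,s),\label{eq:aD}\\
m(y',s)-m(y,s)\le D(y,s)\qquad\text{if }|y-y'|\le s.\label{eq:step}
\end{gather}
For $U\in\A(\Lambda)$, $t\ge2+\delta$ and $r\le1$, Proposition \ref{prop:count} gives
\begin{equation}\label{eq:vol}
|\{x\in Q:\nu^*(x,r)>t\}|\le C(\Lambda/t)^\alpha r^{3/2}.
\end{equation}
We integrate this bound over $t\ge\max\{3,\Lambda r^{1/\alpha}\}$, and use the bound $|Q|$ for smaller $t$. This yields
\begin{equation}\label{eq:mean}
\int_Q\nu^*(x,r)\,dx\le C(1+\Lambda r^{1/\alpha}).
\end{equation}

The first two lemmas deal, respectively, with the case where $b$ is much larger than $a$ and the case where they are comparable.

\begin{lemma}\label{lem:unstable}
There is $c_1=c_1(N)>0$ such that, if $b\ge1/c_1$, then
\[
D(y,1/32)\ge c_1b\qquad\text{and}\qquad a(y,1/2)\ge c_1b
\]
on a subset of $B_{33L}$ of measure at least $c_1$.
\end{lemma}

\begin{proof}
Let $p$ be a maximum point of $u$ on $\overline{B_{32L}}$. For large $b$ we have $\log u(p)\ge m(0,16L)+cb$. Let $s=1/32$ and $n=1024L$. If $z\in B_s$, then $m(z+p,s)\ge m(z,s)+cb$. By \eqref{eq:step}, $D(z+ip/n,s)\ge cb/n$ for some $0\le i<n$. The same index $i$ works for a set of points $z$ of measure at least $|B_s|/n$. It remains to apply \eqref{eq:aD}.
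\end{proof}

\begin{lemma}\label{lem:stable}
For every $M\ge1$ there is $c_2=c_2(N,M)>0$ with the following property. If $b\le Ma$ and $a\ge1/c_2$, then there are $p\in\overline{B_{1/2}}$ and a set $X\subset B_{1/8}(p)$ with $|X|\ge c_2$ such that
\[
m(x,e^{-c_2a})\ge m(0,1/4)+c_2a\qquad\text{for every }x\in X.
\]
\end{lemma}

\begin{proof}
Let $p$ be a maximum point of $u$ on $\overline{B_{1/2}}$. For large $a$, Lemma \ref{lem:basic}(ii) gives
\[
\log u(p)\ge m(0,1/4)+c_0a,\qquad m(p,1)\le m(0,2)\le\log u(p)+CMa,
\]
where $c_0=c_0(N)$. Since $m(p,s)\ge\log u(p)$ for every $s$, we get for all $j\ge1$
\[
j\,\nu(p,2^{-j})\le C\sum_{i=1}^j\big(1+D(p,2^{-i})\big)\le C(j+Ma).
\]
Put $\rho=2^{-j}/(16L)$. By \eqref{eq:recenter}, $U(p+\rho\,\cdot)\in\A(\Lambda')$ with $\Lambda'=C(1+Ma/j)$.

For $x\in p+\rho Q\subset B_{1/8}(p)$ and $J\ge1$, consider the nonnegative difference $m(x,\sqrt N\rho)-m(x,2^{-J}\rho)$. It is at most the sum of the values of $D(x,\cdot)$ at the intermediate radii $2^{-i}\rho$. By Lemma \ref{lem:basic}(ii) and \eqref{eq:mean}, its average over $p+\rho Q$ is at most $C(\Lambda'+J)$. Moreover $m(x,\sqrt N\rho)\ge\log u(p)$. Hence, on a set $X$ filling at least half of this cube,
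\[
m(x,2^{-J}\rho)\ge m(0,1/4)+c_0a-C(Ma/j+J),
\]
with $C=C(N)$. We fix $j$ with $CM/j\le c_0/4$, and take $J=\lfloor c_0a/(4C)\rfloor$.
\end{proof}

We now fix $T=T(N)>3\max\{1,C_*\}$ so large that $\nu(x,r)\ge T$ implies $D(x,r)>D_0$. Define
\[
F(x,r)=\begin{cases}r^{-1}\sqrt{a(x,r)}&\text{if }a(x,r)\ge T,\\[2pt]0&\text{otherwise}.\end{cases}
\]
Because of the square root, the average of $F$ increases when a large frequency is distributed among smaller balls.

\begin{lemma}\label{lem:gain}
There are a dyadic number $\sigma\le1/2$ and a constant $\Lambda_1$, depending only on $N$, such that $b\ge\Lambda_1$ implies
\[
4|B_{33L}|\,\sqrt a\le\int_{B_{33L}}\big(F(y,1/2)+F(y,\sigma)\big)\,dy .
\]
\end{lemma}

\begin{proof}
For large $b$, Lemma \ref{lem:unstable} gives $\int_{B_{33L}}F(y,1/2)\,dy\ge c\sqrt b$. This settles the case $b\ge Ma$, for a suitable $M=M(N)$ that we now fix.

Suppose that $b<Ma$. We shall first choose $\sigma$ small, and then $\Lambda_1$ large in terms of $\sigma$; note that $a>\Lambda_1/M$. The constants below are independent of $\sigma$. Take $p$ and $X$ from Lemma \ref{lem:stable}, and put $s=\sigma/16$ and $n=\lceil1/s\rceil$. For $x\in X$ we have $B_s(x-p)\subset B_{1/4}$, and $s\ge e^{-c_2a}$. Hence, by \eqref{eq:step},
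\[
c_2a\le m(x,s)-m(x-p,s)\le\sum_{i=0}^{n-1}D(x-p+ip/n,\,s).
\]
All these points lie in $Q$. Integrating over $X$ and using \eqref{eq:aD}, we find
\[
\int_Qa(y,\sigma)\,dy\ge c\,\sigma a .
\]
Let $t=a\sigma^{1/(4\alpha)}$, which exceeds $T$ if $\Lambda_1$ is large. By \eqref{eq:recenter}, $U\in\A(Ca)$. By \eqref{eq:vol}, the set where $a(y,\sigma)>t$ contributes at most $Ca\sigma^{5/4}$ to the last integral. The set where $a(y,\sigma)<T$ contributes at most $2^NT$. For small $\sigma$ and large $\Lambda_1$, the remaining set thus contributes at least $c\sigma a/2$. On that set $F(y,\sigma)\ge\sigma^{-1}t^{-1/2}a(y,\sigma)$. Therefore
\[
\int_QF(y,\sigma)\,dy\ge c\,a\,t^{-1/2}=c\,\sigma^{-1/(8\alpha)}\sqrt a ,
\]
and the claim follows when $\sigma$ is small enough.
\end{proof}

Let $r_1$ be the largest dyadic number with $66Lr_1\le1$. Sums over $r$ will run over the dyadic numbers $r\le r_1$.

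\begin{prop}\label{prop:sum}
For every $U\in\G^K$,
\[
\sum_r\frac1r\,\big|\{x\in Q:\ a(x,r)\ge T\}\big|\le C\,\Hh(\Gamma\cap B_L),
\]
where $C$ depends only on $N$.
\end{prop}

\begin{proof}
Let $\Omega_r$ be the open ball of radius $\sqrt N+2-66Lr$ centered at the origin. It contains $Q$. Put $I(r)=\int_{\Omega_r}F(x,r)\,dx$. It suffices to bound $\sum_rI(r)$.

This sum is finite. Indeed, for the given $U$ the frequencies involved are bounded, and \eqref{eq:vol}, applied on finitely many cubes, gives $I(r)\le C_Ur^{1/2}$. We write $I=I'+I''$, where $I'$ is the integral over $\{b(x,r)\ge\Lambda_1\}$.

\smallskip
\noindent STEP 1. Large frequencies are absorbed.

If $b(x,r)\ge\Lambda_1$, Lemma \ref{lem:gain} and rescaling give
\[
F(x,r)\le\frac1{4|B_{33Lr}|}\int_{B_{33Lr}(x)}\big(F(y,r/2)+F(y,\sigma r)\big)\,dy .
\]
For $x\in\Omega_r$ we have $B_{33Lr}(x)\subset\Omega_{r/2}\subset\Omega_{\sigma r}$. By Fubini's theorem, $I'(r)\le\frac14\big(I(r/2)+I(\sigma r)\big)$. Summing in $r$, we obtain
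\[
\sum_rI(r)\le2\sum_rI''(r).
\]

\noindent STEP 2. Bounded frequencies produce nodal measure at their own scale.

Suppose first that $a(0,1)\ge T$ and $b(0,1)<\Lambda_1$, so that $U\in\A(C_*\Lambda_1)$. By the choice of $T$ and Lemma \ref{lem:basic}(iv), $u$ has a zero in $B_{3/4}$. Lemma \ref{lem:base} then gives $\Hh(\Gamma\cap Q)\ge c$. By Corollary \ref{coro:nodal}, there is $\rho=\rho(N)>0$ with $\Hh(\Gamma\cap Q\setminus E_\rho)\ge c/2$. Furthermore, Lemma \ref{lem:basic}(iii) gives $\nu(y,16L)\ge T/C_*>2+\delta$ for all $y\in Q$.

Now define
\[
\Gamma(r)=\{y\in\Gamma\cap B_L:\ \nu^*(y,\rho r)\le2+\delta<\nu^*(y,16Lr)\}.
\]
If $x\in\Omega_r$, $a(x,r)\ge T$ and $b(x,r)<\Lambda_1$, the preceding paragraph, rescaled, shows that $\Hh\big(\Gamma(r)\cap(x+rQ)\big)\ge cr^{N-1}$. At these points $F(x,r)\le C/r$. Integrating in $x$, we obtain
\[
I''(r)\le C\,\Hh(\Gamma(r)).
\]
Since $\nu^*(y,\cdot)$ is nondecreasing, each $y$ belongs to $\Gamma(r)$ for at most $1+\log_2(16L/\rho)$ dyadic values of $r$. The proposition follows.
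\end{proof}

\begin{lemma}\label{lem:linear}
Let $U\in\G^K$ have a zero in $B_{3/4}$, and suppose that $b\le Ma$. Then $\Hh(\Gamma\cap B_L)\ge c(N,M)\,a$.
\end{lemma}

\begin{proof}
We have $U\in\A(C_*Ma)$. By Lemma \ref{lem:base}, we may therefore assume that $a$ is larger than any given constant depending on $N$ and $M$.

For $x\in Q$, let $\ell(x)$ be the smaller of $r_1/64$ and
\[
\inf\{s+|x-y|:\ y\in2Q,\ 0<s\le1,\ \nu^*(y,s)>C_*T\}.
\]
The function $\ell$ is $1$--Lipschitz, and $\nu^*(x,s)\le C_*T$ for $s<\ell(x)$. By Lemma \ref{lem:basic}(iii),
\begin{equation}\label{eq:ell}
\ell(x)<s\le r_1/64\quad\Longrightarrow\quad a(x,64s)=\nu(x,16s)>T .
\end{equation}
Thus Proposition \ref{prop:sum} gives
\begin{equation}\label{eq:ellup}
\int_Q\frac{dx}{\ell(x)}\le C+C\,\Hh(\Gamma\cap B_L).
\end{equation}
We now bound this integral from below.

Take $p$ and $X$ from Lemma \ref{lem:stable}, and let $s=8e^{-c_2a}$. By \eqref{eq:ell} and Proposition \ref{prop:count}, the set $\{\ell<s\}$ can be covered by $Ca^\alpha s^{3/2-N}$ balls of radius $16s$. The points $x\in X$ for which the segment $[x-p,x]$ meets this set therefore have total measure at most $Ca^\alpha s^{1/2}$. For large $a$ this is less than $|X|/2$. We discard these points.

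For each remaining $x$, move along the segment from $x_0=x-p$ to $x_n=x$ with steps $|x_{i+1}-x_i|=\ell(x_i)/32$, the last of which may be shorter. As $\ell$ is $1$--Lipschitz,
\[
n\le1+C\int_0^1\frac{dt}{\ell(x-p+tp)} .
\]
Put $s_i=\ell(x_i)/8$. Then $B_{s_{i+1}}(x_{i+1})\subset B_{2s_i}(x_i)$, and so
\[
m(x_{i+1},s_{i+1})-m(x_i,s_i)\le D(x_i,s_i)\le C\nu(x_i,\ell(x_i)/2)\le C .
\]
Since $B_{s_0}(x_0)\subset B_{1/4}$ and $s_n\ge e^{-c_2a}$, Lemma \ref{lem:stable} implies $c_2a\le Cn$. Integrating in $x$, we find $\int_Qdx/\ell\ge ca$ for large $a$. Together with \eqref{eq:ellup}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:lower}]
Let $\Theta=\log(\sup_{B_{1/2}}u/\sup_{B_{1/4}}u)$, $\rho=1/(2K)$ and $s=\rho r_1/16$. Suppose first that $\Theta$ exceeds a large constant depending on $N$. Applying \eqref{eq:step} along the segment from the origin to a maximum point of $u$ on $\overline{B_{1/2}}$, we find $z\in\overline{B_{1/2}}$ with $D(z,s)\ge c\,\Theta>D_0$. For the other values of $\Theta$ we take $z=0$.

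We replace $U$ by $U(z+\rho\,\cdot)\in\G^K$. In both cases the new configuration has a zero in $B_{3r_1/4}$ and satisfies $a(0,r_1)\ge c(1+\Theta)$. It is enough to show that its nodal set has measure at least $c\,a(0,r_1)$ in $B_1$.

Let $M=M(N)$ be large, and start from $(x,r)=(0,r_1)$. Suppose that $b(x,r)>Ma(x,r)$, so that in particular $b(x,r)>M/2$. Lemma \ref{lem:unstable} then provides $y\in B_{33Lr}(x)$ with
\[
a(y,r/2)\ge2^Na(x,r),\qquad D(y,r/32)>D_0 ,
\]
and we replace $(x,r)$ by $(y,r/2)$. Along this procedure the balls $B_{66Lr}(x)$ are nested and contained in $B_1$, the ball $B_{3r/4}(x)$ always contains a zero, and $r^{N-1}a(x,r)$ increases.

The procedure stops, because $a(x,r)\le2\max_{\overline{B_1}}\nu(\cdot,1)<\infty$. At the last pair we have $b(x,r)\le Ma(x,r)$, and Lemma \ref{lem:linear} gives
\[
\Hh(\Gamma\cap B_1)\ge c\,r^{N-1}a(x,r)\ge c\,r_1^{N-1}a(0,r_1).\qedhere
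\]
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Critical spectral partitions}

We call $U$ a \emph{critical spectral partition} if it satisfies \eqref{eq:pde} and \eqref{eq:law} with $f_i(x,s)=\lambda_is$. By \cite[Section 8.2]{TT}, suitable multiples of the ground states of an optimal partition are of this kind, both for the maximum and for the power means of the first Dirichlet eigenvalues. So are the restrictions of a Laplace eigenfunction to its nodal domains, taken in absolute value. No minimality is required in the next result.

\begin{coro}\label{coro:yau}
Let $U$ be a critical spectral partition with $1\le\lambda\le\lambda_i\le\kappa\lambda$ for all $i$.
\begin{itemize}
\item[(i)] If $B_R(x)\subset\Omega$ and $R\ge C(N)/\sqrt\lambda$, then
\[
\Hh(\Gamma_U\cap B_R(x))\ge c(N,\kappa)\,\sqrt\lambda\,R^N .
\]
\item[(ii)] If $U$ is defined on a flat torus $\mathbb T$, then
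\[
c\,\sqrt\lambda\le\Hh(\Gamma_U)\le C\lambda^{\beta},
\]
where $\beta=\beta(N)$, and $c,C$ depend only on $\mathbb T$ and $\kappa$.
\end{itemize}
\end{coro}

\begin{proof}
Choose $C_2=C_2(N)\ge1$ so that a ball of radius $r=C_2/\sqrt\lambda$ has first Dirichlet eigenvalue less than $\lambda$. Such a ball carries no positive solution of $-\Delta w=\lambda_iw$, and hence it meets $\Gamma_U$. If $R\ge3r$, the ball $B_R(x)$ contains at least $c(R/r)^N$ disjoint balls of radius $3r$, each with a zero within distance $r$ of its center. At each of these zeros we apply Theorem \ref{teo:lower} at the scale $(\kappa\lambda)^{-1/2}$. This proves (i).

For (ii) we lift $U$ to $\R^N$. The lower bound follows from (i) as $R\to\infty$. For the upper bound, fix a ball $B_R$ containing a fundamental domain. By periodicity, $\|U\|_{L^2(B_{2R})}\le C\|U\|_{L^2(B_R)}$, and Theorem \ref{teo:upper} applies with $d=\kappa\lambda R^2$.
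\end{proof}

\subsection{Limits of strongly competing systems}

By \cite{NTTV} and \cite[Theorem 8.1]{TT}, the nontrivial limits as $k\to\infty$ of uniformly bounded positive solutions of the Gross--Pitaevskii system
\[
-\Delta u_i+\lambda_iu_i=\omega_iu_i^3-k\,u_i\sum_{j\ne i}u_j^2,\qquad u_i\in H^1_0(\Omega),
\]
in a smooth bounded domain of dimension $2$ or $3$, satisfy \eqref{eq:pde} and \eqref{eq:law}. Here one can take $d=\max_i(|\lambda_i|+|\omega_i|\,\|U\|_\infty^2)$. The limits of the symmetric Lotka--Volterra systems of \cite[Section 8.2]{TT} also satisfy these conditions.

Theorems \ref{teo:upper} and \ref{teo:lower} therefore apply to all these limits, including those of excited states. In particular, if $x$ lies on the interface, $B_{2r}(x)\subset\Omega$ and $dr^2\le1$, then the interface has measure at least $c(N)\,r^{N-1}$ in $B_r(x)$, whatever the number of species and the ratios of their amplitudes.

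\end{document}
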